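\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Optimal Percolation Thresholds for Achlioptas Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In an \emph{Achlioptas process} a player builds a graph on $n$ vertices by keeping, in each round, one of $r\ge2$ random edges. The problem for which the model was introduced is how far this freedom can move the birth of the giant component. We show that for every $r$ this problem has a sharp threshold. There is a computable constant $t^+$ such that for $t<t^+$ a finite succession of bounded size rules keeps all components of size $O(\log n)$ for $tn$ rounds, whereas for $t>t^+$ every online strategy produces a giant. A corresponding threshold exists for accelerating the giant. We then describe optimal play: it greedily minimizes a time-dependent potential that solves an explicit backward equation. It follows that the product rule, which Bollob\'as proposed as the best way to delay the giant, is not optimal. Finally, we show that $t^+=1-e^{-r+o(r)}$ as $r\to\infty$.
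\end{abstract}

\section{Introduction and Results}

A small amount of choice can change a random process a great deal. The standard example is load balancing. When $n$ balls are placed in $n$ bins, letting each ball take the emptier of two random bins reduces the highest load from about $\log n/\log\log n$ to order $\log\log n$, see~\cite{ABKU}. Once choice is known to help, one wants to know how much it can help, and which way of choosing is best.

For random graphs these questions go back to Achlioptas in 2000. Fix an even number $\ell=2r\ge4$. An \emph{$\ell$-Achlioptas process} starts with the empty graph $G_0$ on $[n]=\{1,\dots,n\}$. In round $N$ a player sees independent uniform vertices $v_1,\dots,v_\ell$ and obtains $G_N$ from $G_{N-1}$ by adding one of the $r$ pairs $(v_{2i-1},v_{2i})$ as an edge. If she always takes the first pair, she gets the Erd\H os--R\'enyi process, in which a component of linear size appears after about $n/2$ rounds~\cite{ER}. Achlioptas asked whether she can postpone this moment. Bollob\'as suggested that the best rule for doing so should be the \emph{product rule}, which takes a pair minimizing the product of the two component sizes; see~\cite{RWcont,RWde} for this history.

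The best possible delay has so far been known only through separate lower and upper bounds. For $\ell=4$, Bohman and Frieze~\cite{BF} avoided a giant for $0.535n$ rounds. Spencer and Wormald~\cite{SW} showed that each \emph{bounded size rule} has a critical time, and found by numerical integration a rule that reaches $0.829n$. Simulations place the transition of the product rule near $0.888n$~\cite{ADS}. In the other direction, no strategy avoids a giant for $0.965n$ rounds, by Bohman, Frieze and Wormald~\cite{BFW}, and Cob\^arzan~\cite{Cob} lowered this to $0.946n$. Bounds for the opposite task of creating a giant quickly are in~\cite{FGS,BKr,SW}.

Exact answers are known for some related problems. Bohman and Kim~\cite{BKim} found the threshold for the offline version, in which all offers are shown in advance. Beveridge, Bohman, Frieze and Pikhurko~\cite{BBFP} proved that the product rule is asymptotically optimal when two players with opposite aims alternate. MacRury and Surya~\cite{MS} obtained sharp thresholds in adaptive processes for properties that can be restored quickly after the loss of an edge. For connectivity, Einarsson, Lengler, Mousset, Panagiotou and Steger~\cite{ELMPS} showed that one bounded size rule, the lexicographic rule, is asymptotically fastest among all strategies. Their argument only has to follow the isolated vertices. The birth of the giant depends on components of all sizes, and to our knowledge it was open whether the online problem has a threshold at all.

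In this paper we prove that it has one, both for delaying and for accelerating, and that bounded size rules approach it if they may be exchanged finitely many times. We derive an equation that optimal play must satisfy, and we use it to refute Bollob\'as' suggestion for every $\ell$. We also determine the exponential rate at which the threshold tends to $1$ as the number of choices grows.

\paragraph{Outline} The rest of this section contains the definitions, the theorems and two results that we quote. Section~\ref{sec:traj} relates arbitrary strategies to a deterministic control system. In Section~\ref{sec:thin} we show how to turn a strategy that avoids a giant into one that keeps the susceptibility bounded, and we prove Theorem~\ref{thm:main}. Section~\ref{sec:opt} treats optimal play. Section~\ref{sec:ex} deals with specific rules and with large $\ell$.

\subsection{Schedules and Trajectories}

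A \emph{strategy} is any online method of choosing. It may depend on $n$, on the whole history and on private randomness. We write $L_1(G)$ for the size of the largest component of $G$, and $G_{tn}$ for $G_{\lfloor tn\rfloor}$. An event holds \emph{with high probability} (whp) if its probability tends to $1$ as $n\to\infty$.

For $K\in\NN$ let $S_K=\{1,\dots,K,\omega\}$, where $\omega$ stands for all sizes above $K$. In formulas we give $\omega$ the value $K+1$. Let $c_K(v)\in S_K$ be the size of the component of $v$, truncated at $K+1$. As in~\cite{ELMPS}, a \emph{$(K,\ell)$-rule}, or bounded size rule, is a map $S_K^\ell\to[r]$ that selects a pair on the basis of $(c_K(v_1),\dots,c_K(v_\ell))$. A \emph{schedule} consists of times $0=t_0<t_1<\dots<t_m=\infty$ and $(K,\ell)$-rules $\mathsf R_1,\dots,\mathsf R_m$, none of which depend on $n$. It uses $\mathsf R_j$ in the rounds $N\in(t_{j-1}n,t_jn]$.

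\begin{theorem}\label{thm:main}
For every even $\ell\ge4$ there are constants $0<t^-\le t^+<1$ with the following properties.
\begin{enumerate}
\item[(a)] If $t<t^+$, there are a schedule and a constant $C$ such that whp $L_1(G_{tn})\le C\log n$.
\item[(b)] If $t>t^+$, there is $\delta>0$ such that for every strategy whp $L_1(G_{tn})\ge\delta n$.
\item[(c)] If $t<t^-$, there is $C$ such that for every strategy whp $L_1(G_{tn})\le C\log n$. If $t>t^-$, there are a schedule and $\delta>0$ such that whp $L_1(G_{tn})\ge\delta n$.
\item[(d)] There is an algorithm that computes $t^+$ and $t^-$ from $\ell$ to any given accuracy.
\end{enumerate}
\end{theorem}

To describe $t^+$ we need a deterministic version of the process. Let $K\in\NN\cup\{\infty\}$, with $S_\infty=\NN$, and put $x\oplus y=\min\{x+y,K+1\}$. For $f\colon S_K\to\RR$ define
\[
Df(x,y)=x\big(f(x\oplus y)-f(x)\big)+y\big(f(x\oplus y)-f(y)\big).
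\]
This is the change of $\sum_vf(c_K(v))$ when two components of truncated sizes $x$ and $y$ merge. A \emph{control} assigns to each time $t$ and each $\bs\in S_K^\ell$ a probability distribution $p_t(\cdot\mid\bs)$ on $[r]$, measurably in $t$. Given a probability vector $z(t)$ on $S_K$, let $X_1,\dots,X_\ell$ be independent with law $z(t)$. Draw $i$ from $p_t(\cdot\mid X_1,\dots,X_\ell)$ and let $(U,V)=(X_{2i-1},X_{2i})$ be the chosen pair. We write $\EE_t$ for the expectation in this experiment, and $\ip zf=\sum_xz_xf(x)$.

A family of probability vectors $z(t)$, $0\le t\le T$, is a \emph{$K$-trajectory} with control $p$ if
\begin{equation}\label{eq:traj}
\ip{z(t)}f=f(1)+\int_0^t\EE_s[Df(U,V)]\,ds\qquad(0\le t\le T)
\end{equation}
for all $f$ when $K$ is finite, and for all eventually constant $f$ when $K=\infty$. For $K=\infty$ we simply speak of a \emph{trajectory}. The condition $\sum_{x\in\NN}z_x(t)=1$ then expresses the absence of a giant. The constant in Theorem~\ref{thm:main} is
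\[
t^+=\sup\{T\mid\text{there is a trajectory on }[0,T]\}.
\]
A trajectory on $[0,t^+]$ is called \emph{optimal}.

\begin{theorem}\label{thm:opt}
Optimal trajectories exist. For every optimal trajectory $z$ with control $p$ there are functions $\psi_t\colon\NN\to[0,\infty)$, $0<t\le t^+$, with $D\psi_t\ge0$, such that the following hold for $W_t=\min_{i\in[r]}D\psi_t(X_{2i-1},X_{2i})$.
\begin{enumerate}
\item[(a)] For almost all $t$ and all $\bs\in\NN^\ell$, the control selects only pairs that minimize $D\psi_t$.
\item[(b)] For all $x\in\NN$ and $0<t\le t^+$,
\[
\psi_t(x)=\ell\int_t^{t^+}\EE_s[W_s\mid X_1=x]\,ds.
\]
\item[(c)] $\EE_t[W_t]=1$ for almost all $t$, and $\ip{z(t)}{\psi_t}\le(\ell-1)(t^+-t)$ for all $t$.
\end{enumerate}
\end{theorem}

Informally, $D\psi_t(x,y)$ is the number of rounds that the player loses by merging components of sizes $x$ and $y$ at time $t$. The product rule has the form required in (a), with $\psi(x)=x$. It turns out to be incompatible with (b) and (c). In the next theorem, the \emph{sum rule} takes the first pair that minimizes the sum of the two component sizes.

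\begin{theorem}\label{thm:product}
Let $\ell\ge4$ be even. Consider the product rule with ties broken in any way, the sum rule, or a single $(K,\ell)$-rule. Then there are $t<t^+$ and $\delta>0$ such that whp $L_1(G_{tn})\ge\delta n$.
\end{theorem}

Thus some schedule still has only logarithmic components a linear number of rounds after the product rule has created a giant. Our last result concerns many choices.

\begin{theorem}\label{thm:many}
As $\ell\to\infty$ we have $1-t^+=e^{-\ell/2+o(\ell)}$.
\end{theorem}

\begin{remark}
We do not obtain a closed form for $t^+$, and the algorithm in Theorem~\ref{thm:main}~(d) is far too slow to give its digits in practice. We also leave open whether $t^+$ is attained by some time-independent rule that looks at untruncated component sizes.
\end{remark}

\subsection{Further Terminology and Prerequisites}

The \emph{susceptibility} $\chi(G)$ is the average size of the component containing a vertex of $G$, and $\chi_K(G)=\frac1n\sum_vc_K(v)$. For a $K$-trajectory we write $\chi(t)=\sum_xxz_x(t)$ and $z_{\ge k}=\sum_{x\ge k}z_x$, and similarly $z_{\le k}$. A dot denotes the time derivative, and relations between derivatives are meant almost everywhere. We put $a_+=\max\{a,0\}$. We will often use that $Df\ge0$ for nondecreasing $f$.

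A graph has an \emph{$(A,\gamma)$-tail} if for every $k$ at most $Ae^{-\gamma k}n$ vertices lie in components of size at least $k$. This implies $L_1\le\gamma^{-1}\log(An)$.

\begin{lemma}[{Riordan and Warnke~\cite[Lemma 4]{RWcont}}]\label{lem:RW}
Fix $0<\alpha\le1$, $k\in\NN$ and $t\ge0$. For every strategy the following holds whp. If at least $\alpha n$ vertices of $G_{tn}$ lie in components of size at least $k$, then $\lceil4\alpha^{1-\ell}n/k\rceil$ rounds later some component has more than $\alpha n/\ell^2$ vertices.
\end{lemma}

\begin{theorem}[{Spencer and Wormald~\cite[Theorem 3.1]{SW}}]\label{thm:SW}
Fix $A,\gamma,M,a>0$. Let $G$ be a graph on $[n]$ with an $(A,\gamma)$-tail, and let $G^+$ be its union with the binomial random graph $G(n,a/n)$.
\begin{enumerate}
\item[(a)] If $\chi(G)\le M$ and $aM<1$, then whp $G^+$ has an $(A',\gamma')$-tail.
\item[(b)] If $\chi(G)>M$ and $aM>1$, then whp $L_1(G^+)\ge\delta n$.
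\end{enumerate}
Here $A',\gamma',\delta>0$ depend only on $A,\gamma,M,a$.
\end{theorem}

\section{Trajectories of an Achlioptas Process}\label{sec:traj}

For finite $K$, equation~\eqref{eq:traj} reads $\dot z=F(z,p_t)$, where
\begin{equation}\label{eq:F}
\ip{F(z,p)}f=\sum_{\bs\in S_K^\ell}z_{s_1}\cdots z_{s_\ell}\sum_{i=1}^rp(i\mid\bs)\,Df(s_{2i-1},s_{2i}).
\end{equation}
The field $F$ is polynomial in $z$ and linear in $p$, and it preserves the simplex. So each control determines a unique $K$-trajectory for all times. If $K\le K'\le\infty$, then truncating the sizes \emph{projects} a $K'$-trajectory to a $K$-trajectory, whose control is the conditional law of the chosen index given the truncated sizes. Conversely, for finite $K'$ every $K$-trajectory is such a projection, since its control can also be applied on $S_{K'}$.

We start with some elementary properties. The tail bounds and part (d) of the next lemma are deterministic forms of the arguments in~\cite{RWcont}.

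\begin{lemma}\label{lem:basic}
Let $z$ be a $K$-trajectory on $[0,T]$, and let $k\in S_K$ and $0\le t\le T$.
\begin{enumerate}
\item[(a)] We have $0\le\dot z_{\ge k}\le2k$ and $\dot z_k\ge-\ell kz_k$. If $t>0$, then $z_k(t)>0$.
\item[(b)] If $k\le K<\infty$, then $k(T-t)\big(z_{\ge k}(t)-z_\omega(T)\big)_+^\ell\le1$.
\item[(c)] If $K=\infty$, then $\sum_xz_x(t)/x=1-t$ and $k(T-t)z_{\ge k}(t)^{\ell-1}\le2$.
\item[(d)] Every trajectory on a half-open interval $[0,T)$ extends to $[0,T]$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Proof of (a).} The first claim holds because $0\le D\one_{\ge k}\le2k$. Next, $D\one_k(x,y)\ge-k(\one_{x=k}+\one_{y=k})$, and the expected number of $j$ with $X_j=k$ is $\ell z_k$. For $k\ge2$, the offers in which all pairs equal $(1,k-1)$ give the better bound $\dot z_k\ge k(z_1z_{k-1})^r-\ell kz_k$. Positivity follows by induction on $k$.

\medskip\noindent\emph{Proof of (b).} Let $f(x)=(1-k/x)_+$ for $x\le K$, and $f(\omega)=1$. Then $Df\ge0$, and $Df(x,y)\ge k$ if $k\le x,y\le K$. So on $[t,T]$ the function $\ip zf$, which takes values in $[0,1]$, grows at rate at least $k(z_{\ge k}(t)-z_\omega(T))_+^\ell$.

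\medskip\noindent\emph{Proof of (c).} By~\eqref{eq:traj},
\begin{equation}\label{eq:count}
\dot z_x/x=\EE_t[\one_{U+V=x}-\one_{U=x}-\one_{V=x}],\qquad\text{so}\qquad\sum_x|\dot z_x|/x\le3.
\end{equation}
Hence~\eqref{eq:traj} also holds for $f(x)=c+h(x)/x$ with $c$ constant and $h$ bounded. Taking $f(x)=1/x$ gives the identity. Now take $f(x)=(1-k/x)_+$, and put $g=\ip zf\le z_{\ge k}$ and $\alpha=z_{\ge k}(t)$. On $[t,T]$ we have $\dot g\ge kz_{\ge k}^\ell\ge k\max\{\alpha,g\}^\ell$. Therefore $k(T-t)\le\int_0^\infty\max\{\alpha,y\}^{-\ell}dy\le2\alpha^{1-\ell}$.

\medskip\noindent\emph{Proof of (d).} Each $z_x$ is Lipschitz, so it has a limit $z_x(T)$. Suppose that $\theta=1-\sum_xz_x(T)>0$. For large $k$ put $t_k=T-\theta/(4k)$. Then $z_{\ge k}(t_k)\ge\theta/2$ by (a). By (c) there is an integer $B$, independent of $k$, with $z_{\ge Bk}(t_k)\le\theta/4$. Using (a) again,
\[
\sum_{k\le x<Bk}z_x(T)\ge\tfrac\theta4e^{-\ell B\theta/4}.
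\]
This cannot hold for all large $k$, since $\sum_xz_x(T)$ converges.
\end{proof}

It is convenient to treat general strategies and particular rules together. A \emph{restriction} $\cA$ assigns a nonempty set $\cA(\bs)\subseteq[r]$ to each $\bs\in\NN^\ell$. A strategy \emph{obeys} $\cA$ if it chooses from $\cA(\bs)$ whenever the offered component sizes are $\bs$. A $K$-trajectory obeys $\cA$ if it has a control for which $p_t(\cdot\mid\bs)$ is supported on $\cA(\bs)$ whenever all entries of $\bs$ are at most $K$.

\begin{lemma}\label{lem:compact}
Let $K_j\in\NN$ tend to infinity and let $T_j\to T\in(0,\infty)$. Let $z^j$ be a $K_j$-trajectory with $z^j_\omega(T_j)\to0$. Then along a subsequence every coordinate of $z^j$ converges uniformly on $[0,T]$, and the limit is a trajectory. If all $z^j$ obey $\cA$, then so does the limit.
\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem and a diagonal argument, we may assume that every $z^j_x$ converges uniformly and every function $t\mapsto p^j_t(i\mid\bs)$ converges weak-$*$. For $t<T$, Lemma~\ref{lem:basic}~(b) gives $\limsup_jz^j_{\ge k}(t)\le(k(T-t))^{-1/\ell}$. So the limit $z(t)$ is a probability vector, and $z^j(t)\to z(t)$ in total variation. For eventually constant $f$ the function $Df$ is bounded, so~\eqref{eq:traj} passes to the limit on $[0,T)$. So does the condition on the support of the control. Now apply Lemma~\ref{lem:basic}~(d).
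\end{proof}

The next lemma is a standard combination of the differential equation method~\cite{Wor} with relaxed controls; see~\cite{GGL} for general results of this kind. Let $Z(N)$ be the law of $c_K(v)$ for a uniform vertex $v$ of $G_N$.

\begin{lemma}\label{lem:track}
Fix $K\in\NN$ and $T,\eps>0$, and consider the condition
\begin{equation}\label{eq:track}
\|Z(N)-z(N/n)\|_1\le\eps\qquad\text{for all }N\le Tn.
\end{equation}
\begin{enumerate}
\item[(a)] For every strategy, whp there is a (random) $K$-trajectory $z$ that satisfies~\eqref{eq:track}. If the strategy obeys $\cA$, then $z$ can be taken to obey $\cA$.
\item[(b)] For every $K$-trajectory $z$ there is a schedule for which~\eqref{eq:track} holds whp.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Proof of (a).} Let $p^N(i\mid\bs)$ be the probability that pair $i$ is chosen in round $N+1$, given the past and given that the truncated sizes are $\bs$. If $\bs$ has probability zero, use any permitted index. Given the past, the expectation of $Z(N+1)-Z(N)$ is $F(Z(N),p^N)/n+O(n^{-2})$. The error comes from pairs inside one component of size at most $K$. The increments are $O(1/n)$, so by Azuma's inequality whp
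\[
Z(N)=Z(0)+\frac1n\sum_{m<N}F(Z(m),p^m)+O(n^{-1/3})\qquad\text{for all }N\le Tn.
\]
By Gronwall's inequality, the $K$-trajectory with control $p_t=p^{\lfloor tn\rfloor}$ satisfies~\eqref{eq:track}.

\medskip\noindent\emph{Proof of (b).} The control $p_t$ is the convex combination of the finitely many $(K,\ell)$-rules $\mathsf R$ with weights $w_{\mathsf R}(t)=\prod_{\bs}p_t(\mathsf R(\bs)\mid\bs)$. Cut $[0,T]$ into intervals $I$ of length $h$. In each of them run the rules one after another, giving $\mathsf R$ the time $\int_Iw_{\mathsf R}$. This causes an error $O(h^2)$ per interval. By Gronwall's inequality the $K$-trajectory of the resulting schedule is within $O(h)$ of $z$, with a constant that is computable from $K,\ell,T$. By the proof of (a), whp the process follows this $K$-trajectory.
\end{proof}

\begin{lemma}\label{lem:giant}
Suppose that no trajectory on $[0,T]$ obeys $\cA$. Then there are $t<T$ and $\delta>0$ such that for every strategy obeying $\cA$, whp $L_1(G_{tn})\ge\delta n$.
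\end{lemma}

\begin{proof}
By Lemma~\ref{lem:compact} there is an integer $j>1/T$ such that
\begin{equation}\label{eq:gel}
z_\omega(T-1/j)\ge1/j\quad\text{for all finite $K\ge j$ and all $K$-trajectories obeying $\cA$.}
\end{equation}
Choose $K\ge j$ with $4(2j)^{\ell-1}/K<1/(2j)$. By Lemma~\ref{lem:track}~(a), whp at least $n/(2j)$ vertices lie in components of size more than $K$ after $(T-1/j)n$ rounds. Lemma~\ref{lem:RW} gives the claim with $t=T-1/(2j)$.
\end{proof}

\section{Thinning a Strategy and Proof of Theorem~\ref{thm:main}}\label{sec:thin}

The definition of a trajectory allows infinite susceptibility. Following a trajectory with a schedule therefore does not by itself keep the components small, or even sublinear. We first show what would be enough.

\begin{lemma}\label{lem:criterion}
For every $M\ge1$ there are $K,C\in\NN$ such that for every strategy and every $t\le1$,
\[
\Pr\big[\chi_K(G_{tn})\le M\text{ and }L_1(G_{tn})>C\log n\big]\to0.
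\]
\end{lemma}

\begin{proof}
Put $a=1/(2M+2)$, and split the first $tn$ rounds into $J=\lceil4\ell(M+1)\rceil$ blocks of nearly equal length. At most $an/4+r$ pairs are offered in a block. Ignoring loops, they can be coupled to lie whp in a copy of $G(n,a/n)$ that is independent of the earlier blocks.

The empty graph has an $(A_0,\gamma_0)$-tail with $A_0=e$ and $\gamma_0=1$. Let $(A_{j+1},\gamma_{j+1})$ be the constants given by Theorem~\ref{thm:SW}~(a) for $A_j,\gamma_j,M+1,a$. Choose $K$ such that $\sum_{k>K}A_je^{-\gamma_jk}\le1$ for all $j\le J$. If the graph after $j$ blocks has an $(A_j,\gamma_j)$-tail and satisfies $\chi_K\le M$, then it satisfies $\chi\le M+1$. So whp the graph after $j+1$ blocks has an $(A_{j+1},\gamma_{j+1})$-tail. Since $\chi_K$ never decreases, whp either $\chi_K(G_{tn})>M$ or $G_{tn}$ has an $(A_J,\gamma_J)$-tail.
\end{proof}

We thus need a bound on $\chi_K$ that does not depend on $K$. The idea is to simulate a given strategy, but to let a small fraction of its rounds take place only in the player's imagination. This leaves her some freedom in the real rounds. We show that it is enough to make her choices as good as those of the product rule, up to a constant factor.

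Let $\mu$ be the uniform distribution on $E=[n]^2$, and let $e_1,\dots,e_r$ be independent with law $\mu$. Call a probability distribution $\pi$ on $E$ \emph{feasible} if
\[
\pi(S)\ge\mu(S)^r\qquad\text{for all }S\subseteq E.
\]
These are exactly the possible laws of a pair selected, with randomization, from $e_1,\dots,e_r$. Necessity is clear. For sufficiency, join each offer in $E^r$ to its entries. A set of offers with neighborhood $S$ has probability at most $\mu(S)^r\le\pi(S)$, so the weighted form of Hall's theorem applies. In auction theory this characterization is known as Border's theorem~\cite{Bor}.

\begin{lemma}\label{lem:thin}
For every $\eps>0$ there is $C_\eps$, depending only on $\eps$ and $r$, with the following property. For every feasible $\pi$ and every $g\colon E\to[0,\infty)$ there is a feasible $\pi'\le(1+\eps)\pi$ such that
\[
\sum_e\pi'(e)g(e)\le C_\eps\,\EE\big[\min_{i\in[r]}g(e_i)\big].
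\]
\end{lemma}

\begin{proof}
Let $\pi'$ minimize the left hand side among all feasible distributions that are at most $(1+\eps)\pi$. Call $S$ \emph{tight} if $\pi'(S)=\mu(S)^r$. The sets $\emptyset$ and $E$ are tight. By convexity of $x^r$, the function $S\mapsto\mu(S)^r$ is supermodular, so unions and intersections of tight sets are tight.

Fix $v\ge0$. Let $S=\{g>v\}$, and let $Q$ be the set of $e'\notin S$ with $\pi'(e')<(1+\eps)\pi(e')$. For $e\in S$ and $e'\in Q$, moving a little mass from $e$ to $e'$ would lower the objective. It must therefore violate feasibility, so some tight set contains $e$ but not $e'$. Intersecting over $e'$ and then taking the union over $e$, we find a tight set $S'\supseteq S$ that is disjoint from $Q$. With $\alpha=\mu(S)$ and $\beta=\mu(S'\setminus S)$ we get
\[
\pi'(S)=\mu(S')^r-(1+\eps)\pi(S'\setminus S)\le(\alpha+\beta)^r-(1+\eps)\beta^r\le C_\eps\alpha^r,
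\]
where $C_\eps=\sup_{y\ge0}\big((1+y)^r-(1+\eps)y^r\big)<\infty$. Since $\alpha^r=\Pr[\min_ig(e_i)>v]$, integrating over $v$ proves the lemma.
\end{proof}

The tail exponent in Lemma~\ref{lem:basic}~(c) is exactly what is needed for the smallest product to be linear in the susceptibility.

\begin{lemma}\label{lem:interp}
Let $X_1,\dots,X_\ell$ be independent copies of a bounded random variable $X\ge1$ with $\Pr[X>v]\le Av^{-1/(\ell-1)}$ for all $v\ge1$. Then $\EE[\min_iX_{2i-1}X_{2i}]\le C\,\EE[X]$, where $C$ depends only on $A$ and $\ell$.
\end{lemma}

\begin{proof}
The minimum is at most the geometric mean, so its expectation is at most $\EE[X^{1/r}]^\ell$. Let $\chi=\EE[X]$ and $v_0=\chi^{(\ell-1)/(\ell-2)}$. We use the hypothesis for $v\le v_0$ and Markov's inequality for $v>v_0$. As $r\ge2$, this gives
\begin{align*}
\EE[X^{1/r}]&=1+\frac1r\int_1^\infty v^{1/r-1}\Pr[X>v]\,dv\\
&=O\big(v_0^{1/r-1/(\ell-1)}+\chi v_0^{1/r-1}\big)=O(\chi^{1/\ell}).\qedhere
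\end{align*}
\end{proof}

\begin{lemma}\label{lem:bounded}
For every $t<t^+$ there is $M$ such that for every $K\in\NN$ some $K$-trajectory satisfies $\chi(t)\le M$.
\end{lemma}

\begin{proof}
Choose $\eps>0$ and $T$ with $(1+\eps)t<T<t^+$, and a trajectory $z$ that exists beyond time $T$. By Lemma~\ref{lem:basic}~(c) we have $T\le1$, and there is $A$ with $z_{\ge k}(T)\le\frac A2k^{-1/(\ell-1)}$ for all $k$. Fix $K$. Lemma~\ref{lem:track}~(b), applied to the projection of $z$, gives a schedule $\mathsf S$ whose graphs whp satisfy
\begin{equation}\label{eq:tail}
|\{v\mid c_K(v)\ge k\}|\le Ak^{-1/(\ell-1)}n\qquad\text{for all }k\in S_K
\end{equation}
during the first $Tn$ rounds.

We define a new strategy. The player maintains two graphs $\hat G_m\subseteq\tilde G_m$, both initially empty, of which the first is her real graph. In step $m+1$, let $\pi$ be the law of the pair that $\mathsf S$ would add to $\tilde G_m$ in round $m+1$. Let $g(v,w)=c_K(v)c_K(w)$, with the sizes taken in $\hat G_m$, and let $\pi'$ be given by Lemma~\ref{lem:thin}.
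\begin{itemize}
\item With probability $1/(1+\eps)$ she plays a real round. She selects from the offer so that the chosen pair has law $\pi'$, and adds it to both graphs.
\item Otherwise she privately draws a pair from the probability distribution $((1+\eps)\pi-\pi')/\eps$ and adds it to $\tilde G_m$ only.
\end{itemize}
Given the past, the pair added to $\tilde G_m$ has law $\pi$. So $(\tilde G_m)$ is distributed as the process of $\mathsf S$.

As long as $\tilde G_m$ satisfies~\eqref{eq:tail}, so does its subgraph $\hat G_m$. Adding a pair $e$ increases $\chi_K(\hat G_m)$ by at most $2g(e)/n$. So until~\eqref{eq:tail} fails for $\tilde G_m$, Lemmas~\ref{lem:thin} and~\ref{lem:interp} yield
\[
\EE[\chi_K(\hat G_{m+1})\mid\text{past}]\le(1+C/n)\,\chi_K(\hat G_m),
\]
where $C$ depends on $\eps,A,\ell$ but not on $K$. By stopping and Markov's inequality, $\chi_K(\hat G_{Tn})\le2e^C$ with probability at least $1/2-o(1)$. Whp at least $tn$ of the first $Tn$ steps are real rounds. Hence the new strategy satisfies $\chi_K(G_{tn})\le2e^C$ with probability at least $1/2-o(1)$. By Lemma~\ref{lem:track}~(a), some $K$-trajectory has $\chi(t)\le2e^C+1$.
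\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t^-$ be the supremum of the times $t$ for which $\chi(t)$ is bounded uniformly over all $K\in\NN$ and all $K$-trajectories. Since $\dot\chi\le2\EE_t[UV]\le\ell\chi^2$, we have $t^-\ge1/\ell$. Since $z_\omega\le\chi/K$, Lemma~\ref{lem:compact} gives $t^-\le t^+$. By Lemma~\ref{lem:basic}~(c), $t^+\le1$.

Take trajectories on $[0,T_j]$ with $T_j\to t^+$, and project them to $S_{K_j}$ with $K_j\ge j$ so large that $z_\omega(T_j)\le1/j$. Lemma~\ref{lem:compact} then provides an optimal trajectory $z$. It satisfies
\begin{equation}\label{eq:isolated}
1-t^+=\sum_xz_x(t^+)/x\ge z_1(t^+)>0.
\end{equation}

\medskip\noindent\emph{Proof of (a).} Take $M$ from Lemma~\ref{lem:bounded}, and then $K$ from Lemma~\ref{lem:criterion} for the bound $M+1$. By Lemma~\ref{lem:track}~(b) some schedule has $\chi_K(G_{tn})\le M+1$ whp. Now apply Lemma~\ref{lem:criterion}.

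\medskip\noindent\emph{Proof of (b).} This is Lemma~\ref{lem:giant} with $\cA(\bs)=[r]$ for all $\bs$.

\medskip\noindent\emph{Proof of (c).} For $t<t^-$ the claim follows from Lemma~\ref{lem:track}~(a) and Lemma~\ref{lem:criterion}. If $t>t^-$, then there are $t'<t$, $K\in\NN$ and a $K$-trajectory with
\begin{equation}\label{eq:large}
(t-t')\chi(t')>2.
\end{equation}
Put $a=t-t'$. Some schedule has $\chi_K(G_{t'n})>2/a$ whp. From time $t'$ on, let it always take the first pair. The next $an$ pairs can be coupled to contain whp a copy of $G(n,a/n)$. Cut each component of $G_{t'n}$ with more than $K$ vertices into sets of between $K+1$ and $2K+1$ vertices, and replace it by disjoint cliques on these sets. The new graph has bounded components and susceptibility more than $2/a$, and each of its components lies in a component of $G_{t'n}$. Theorem~\ref{thm:SW}~(b) gives the giant.

\medskip\noindent\emph{Proof of (d).} Let $t\le1$ and $e^{3\ell(M+1)}<K\le K'<\infty$. Suppose that the projection of a $K'$-trajectory to $S_K$ has susceptibility at most $M$ at time $t$. We claim that the $K'$-trajectory has $\chi(t)\le M+1$. Let $Q=\sum_xx^2z_x$. On $[0,t]$ we have $\chi\le M+Q/K$ and $\dot Q\le3\EE_s[UV(U+V)]\le3\ell\chi Q$. By continuity $Q\le e^{3\ell(M+1)}<K$ throughout, which proves the claim.

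For fixed $K$ and rational $t$, the extreme values of $\chi(t)$ and $z_\omega(t)$ over all $K$-trajectories can be computed to any accuracy. Indeed, by the proof of Lemma~\ref{lem:track}~(b) it suffices to integrate finitely many schedules with switching times on a fine grid. Now consider the following certificates for a rational $t\in(0,1]$, where $M,K$ are integers and $t'<t$ is rational.
\begin{itemize}
\item We have $K>e^{3\ell(M+1)}$, and some $K$-trajectory has $\chi(t)<M$. By the claim and Lemma~\ref{lem:compact} this implies $t\le t^+$. By Lemma~\ref{lem:bounded} such a certificate exists if $t<t^+$.
\item All $K$-trajectories have $K(t-t')z_\omega(t')^{\ell-1}>2$. By Lemma~\ref{lem:basic}~(c) this implies $t\ge t^+$. By~\eqref{eq:gel} such a certificate exists if $t>t^+$.
\item We have $K>e^{3\ell(M+1)}$, and all $K$-trajectories have $\chi(t)<M$. By the claim this implies $t\le t^-$. Such a certificate exists if $t<t^-$.
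\item Some $K$-trajectory satisfies~\eqref{eq:large}. By (c) and its proof this implies $t\ge t^-$. Such a certificate exists if $t>t^-$.
\end{itemize}
Searching through all certificates produces arbitrarily close upper and lower bounds on both constants.
\end{proof}

\section{Optimal Trajectories}\label{sec:opt}

Theorem~\ref{thm:opt} is a maximum principle for an infinite system with a constraint at infinity. We apply Pontryagin's principle to penalized finite systems and let $K\to\infty$. The danger is that the cost of merging escapes to ever larger sizes, so that the limit says nothing. We exclude this by a counting argument. Each of the $\ell$ entries of an offer is charged for its cost, but an offer whose cost escapes has at most $\ell/2$ bounded entries.

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
Existence was shown in the proof of Theorem~\ref{thm:main}. Fix an optimal trajectory $z$ with control $p$.

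\medskip\noindent\emph{The finite problems.} For $K\in\NN$ let $\Lambda=z_{\ge K+1}(t^+)^{-1/2}$, which tends to infinity with $K$, and let
\[
P(t,y)=\sum_{k=2}^{K+1}2^{-k}\big(y_{\ge k}-z_{\ge k}(t)\big)_+^2\qquad(y\in\RR^{S_K}).
\]
For a speed $\sigma\in[0,2]$ and a control $p^K$ on $S_K$, let $y$ solve $\dot y=\sigma F(y,p^K_t)$ with $y(0)=\one_1$. Choose $\sigma$ and $p^K$ to minimize
\[
-\sigma t^++\Lambda y_\omega(t^+)+\int_0^{t^+}P(t,y(t))\,dt.
\]
A minimizer exists by weak-$*$ compactness, since $F$ is linear in the control. We suppress the dependence of $\sigma$ and $y$ on $K$. Comparison with the projection of $z$, at speed $1$, gives
\[
\Lambda y_\omega(t^+)+\int_0^{t^+}P(t,y(t))\,dt\le(\sigma-1)t^++1/\Lambda.
\]
So $y_\omega(t^+)\to0$ and $\liminf\sigma\ge1$. Now $y(\cdot/\sigma)$ is a $K$-trajectory on $[0,\sigma t^+]$. By Lemma~\ref{lem:compact} and the definition of $t^+$ we get $\sigma\to1$, and hence $\int P\to0$. Along a subsequence, $y$ therefore converges to a trajectory $z'$ with $z'_{\ge k}\le z_{\ge k}$ for all $k$. By Lemma~\ref{lem:basic}~(c) every trajectory satisfies $\sum_{k\ge2}z_{\ge k}(t)/(k(k-1))=t$, so $z'=z$. Thus $y_x\to z_x$ uniformly for each $x$, and $y(t)\to z(t)$ in total variation for each $t$.

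Let $q_t=\nabla_yP(t,y(t))=\sum_k2^{1-k}(y_{\ge k}(t)-z_{\ge k}(t))_+\one_{\ge k}$. Both $q_t$ and $Dq_t$ are nonnegative. As $D\one_{\ge k}\le2k$, both tend to $0$ uniformly as $K\to\infty$. Let $\psi^K$ solve the adjoint equation
\[
-\dot\psi^K_t=\sigma\nabla_y\ip{F(y,p^K_t)}{\psi^K_t}+q_t,\qquad\psi^K_{t^+}=\Lambda\one_\omega.
\]
Pontryagin's principle for problems with a free endpoint (see e.g.~\cite[Chapter 6]{BP}) states that for almost all $t$ the value $p^K_t$ minimizes $\ip{F(y(t),\cdot)}{\psi^K_t}$. Let $H^K(t)$ denote this minimum. The derivative of the cost with respect to $\sigma$ is $-t^++\int H^K$. For large $K$ the speed $\sigma$ lies in $(0,2)$, so
\begin{equation}\label{eq:meanH}
\int_0^{t^+}H^K(t)\,dt=t^+.
\end{equation}
Let $\EE^K_t$ refer to independent sizes with law $y(t)$, and put
\[
W^K_t=\min_iD\psi^K_t(X_{2i-1},X_{2i}),\qquad\Psi_t(x)=\EE^K_t[W^K_t\mid X_1=x].
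\]
All coordinates of $y(t)$ are positive for $t>0$, so $p^K_t$ selects a minimizing pair from every offer. By~\eqref{eq:F} and symmetry,
\begin{equation}\label{eq:adj}
H^K(t)=\EE^K_t[W^K_t],\qquad-\dot\psi^K_t=\sigma\ell\Psi_t+q_t.
\end{equation}

\medskip\noindent\emph{Three properties of $\psi^K$.} First, $H^K$ is Lipschitz. For almost all $t$, the function $s\mapsto\ip{F(y(s),p^K_t)}{\psi^K_s}$ touches $H^K$ from above at $s=t$, and so has the same derivative there. By the adjoint equation this derivative is $-\ip{F(y(t),p^K_t)}{q_t}$, which is at most $\max Dq_t$ in absolute value. With~\eqref{eq:meanH} we conclude that $H^K\to1$ uniformly.

Second, $D\psi^K_t\ge0$. Merging three components in two different orders shows that for every $f$,
\begin{equation}\label{eq:cocycle}
Df(a,b)+Df(a\oplus b,c)=Df(a,c)+Df(a\oplus c,b).
\end{equation}
Suppose that $(a,b)$ minimizes $D\psi^K_t$ on $S_K^2$. Then~\eqref{eq:cocycle} gives $D\psi^K_t(a\oplus b,c)\ge D\psi^K_t(a,c)$ for all $c$. So $\Psi_t(a\oplus b)\ge\Psi_t(a)$, and likewise $\Psi_t(a\oplus b)\ge\Psi_t(b)$. Hence $D\Psi_t(a,b)\ge0$. By~\eqref{eq:adj}, the Lipschitz function $t\mapsto\min D\psi^K_t$ is nonincreasing. It is nonnegative at $t^+$, which proves the claim. In particular $W^K_t\ge0$, so $\psi^K_t$ is nonnegative and nonincreasing in $t$.

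Third, $\frac d{dt}\ip y{\psi^K}=\sigma H^K-\sigma\ell H^K-\ip yq\le-\sigma(\ell-1)H^K$. Integrating, we get
\begin{equation}\label{eq:scaling}
\psi^K_0(1)\ge\sigma(\ell-1)t^+.
\end{equation}

\medskip\noindent\emph{The limit.} By~\eqref{eq:adj} we have $\ip y{-\dot\psi^K}\le2\ell$ for large $K$. Also $\psi^K_{t^+}(x)=0$ for $x\le K$. The function $z_x$ is positive on $(0,t^+]$, and $z_1$ is positive on $[0,t^+]$. So along a subsequence each $\psi^K_t(x)$ converges to a limit $\psi_t(x)$, locally uniformly on $(0,t^+]$, and uniformly on $[0,t^+]$ if $x=1$. The limits are locally Lipschitz, and the derivatives converge locally weak-$*$. We have $\psi_t\ge0$, $D\psi_t\ge0$ and $\psi_{t^+}=0$. Put $H(t)=\EE_t[W_t]$. By Fatou's lemma,
\begin{equation}\label{eq:fatou}
H(t)\le1,\qquad-\dot\psi_t(x)\ge\ell\,\EE_t[W_t\mid X_1=x].
\end{equation}

For a bound in the other direction, fix $B\in\NN$ and let $\nu$ be the number of $j$ with $X_j\le B$. Then $\nu\le r+r\one_{\nu>r}$. If $\nu>r$, then some pair has both entries at most $B$. On this event $W^K_t$ is bounded uniformly in $K$, for each fixed $t>0$. So by~\eqref{eq:adj},
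\begin{align*}
\sum_{x\le B}y_x(t)\big(-\dot\psi^K_t(x)\big)&=\sigma\EE^K_t[\nu W^K_t]+o(1)\\
&\le r+r\,\EE_t[W_t\one_{\nu>r}]+o(1).
\end{align*}
The left hand side is at most $2\ell$. We may therefore integrate over any compact interval in $(0,t^+]$, let $K\to\infty$, and then let $B\to\infty$. This gives
\begin{equation}\label{eq:defect}
\ip{z(t)}{-\dot\psi_t}\le r+rH(t).
\end{equation}

\medskip\noindent\emph{No cost escapes.} From now on $(U,V)$ is the pair chosen by the given control $p$. We claim that for $0<t\le t^+$,
\begin{equation}\label{eq:key}
\ip{z(t)}{\psi_t}+\int_t^{t^+}\EE_s[D\psi_s(U,V)]\,ds\le\int_t^{t^+}\big(r+rH(s)\big)\,ds.
\end{equation}
For $a,b>0$ let $h_s(x)=\min\{(ax-x\psi_s(x))_+,b\}$ and
\[
f_s(x)=a-h_s(x)/x=\max\big\{\min\{\psi_s(x),a\},\,a-b/x\big\}.
\]
The inequality $D\psi_s\ge0$ says that $x\psi_s(x)$ is superadditive. So $h_s$ is subadditive, that is, $Df_s\ge0$. Also $\dot\psi_s\le\dot f_s\le0$. By~\eqref{eq:count} and~\eqref{eq:defect} we may apply the product rule to $\sum_xh_s(x)z_x(s)/x$ term by term. We obtain
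\[
\ip{z(t^+)}{f_{t^+}}-\ip{z(t)}{f_t}\ge\int_t^{t^+}\big(\EE_s[Df_s(U,V)]-r-rH(s)\big)\,ds.
\]
As $b\to\infty$ the first term tends to $0$, because $z(t^+)$ is a probability vector on $\NN$. Letting $b\to\infty$ and then $a\to\infty$, we get~\eqref{eq:key} from Fatou's lemma.

Now let $t\to0$ in~\eqref{eq:key}. By~\eqref{eq:scaling}, $\liminf\ip{z(t)}{\psi_t}\ge\psi_0(1)\ge(2r-1)t^+$. Therefore
\[
\int_0^{t^+}\Big(\big(\EE_s[D\psi_s(U,V)]-H(s)\big)+(r-1)\big(1-H(s)\big)\Big)\,ds\le0.
\]
Both summands are nonnegative, so both vanish almost everywhere. Every offer has positive probability, so the first gives (a). The second gives $H=1$, and then~\eqref{eq:key} gives the rest of (c). Finally, \eqref{eq:defect} now reads $\ip{z(t)}{-\dot\psi_t}\le\ell H(t)$. This forces equality in the second part of~\eqref{eq:fatou} for every $x$, which proves (b).
\end{proof}

\section{Examples and Applications}\label{sec:ex}

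In the first two subsections we prove Theorem~\ref{thm:product}. By Lemma~\ref{lem:giant} it suffices to show that no optimal trajectory obeys the restriction defined by the rule. In particular, we need not know whether the rule has a scaling limit. Suppose that such a trajectory exists. Let $\psi$ be as in Theorem~\ref{thm:opt}, and write $D_t=D\psi_t$ and $a_x=a_x(t)=D_t(x,1)$. We use three facts.
\begin{enumerate}
\item[(i)] By Theorem~\ref{thm:opt}~(b), each $D_t(x,y)$ is continuous in $t$ and tends to $0$ as $t\to t^+$.
\item[(ii)] If the rule must choose $(x,y)$ from some offer that also contains $(x',y')$, then $D_t(x,y)\le D_t(x',y')$ for all $t$. This follows from Theorem~\ref{thm:opt}~(a) and continuity.
\item[(iii)] By the definition of $D$, we have $x\psi_t(x)=x\psi_t(1)+\sum_{j<x}a_j$ and $D_t(x,2)=a_x+a_{x+1}-a_1$.
\end{enumerate}

\subsection{Bounded Size Rules and the Sum Rule}

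If all pairs of an offer have the same truncated sizes, then a $(K,\ell)$-rule selects a position that depends only on these truncated sizes. So by (ii), $D_t(x,y)$ depends only on the truncations of $x$ and $y$. By (i) we get $\sup D_t\to0$ as $t\to t^+$. This contradicts $\EE_t[W_t]=1$.

For the sum rule the same reasoning shows that $D_t(x,y)=a_{x+y-1}$. Taking $y=2$ in this identity, (iii) gives $a_x=a_1$ for all $x$. So again $\sup D_t\to0$.

\subsection{The Product Rule}

Here (ii) says that $D_t(x,y)\le D_t(x',y')$ whenever $xy<x'y'$. So $b_x=a_x-a_1$ is nonnegative and nondecreasing in $x$. Comparing $(x,2)$ with $(2x-1,1)$ and $(2x+1,1)$, we get from (iii)
\[
b_{2x-1}\le b_x+b_{x+1}\le b_{2x+1}.
\]
Thus $b_{2x-3}\le2b_x\le b_{2x+1}$ for $x\ge2$. Iterating from $x=4$ gives $b_{2^j+3}\le2^jb_4\le b_{5\cdot2^j-1}$. Hence $b_x\le2xb_4$ for all $x$, and $b_x\ge xb_4/10$ for $x\ge4$. It follows that
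\begin{equation}\label{eq:prodD}
D_t(x,y)\le a_{xy+1}(t)\le a_1(t)+4xy\,b_4(t)
\end{equation}
and, by (iii),
\begin{equation}\label{eq:slope}
\frac{b_4(t)}{20}\le\liminf_{x\to\infty}\frac{\psi_t(x)}x\le\limsup_{x\to\infty}\frac{\psi_t(x)}x\le b_4(t).
\end{equation}

By (i), both $a_1(t)$ and $b_4(t)$ tend to $0$ as $t\to t^+$. Since $\EE_t[W_t]=1$ almost everywhere, \eqref{eq:prodD} shows that $b_4$ is positive at times arbitrarily close to $t^+$. So we can choose $0<t<t'<t^+$ with
\[
0<b_4(t')<b_4(t)/20.
\]
By~\eqref{eq:slope} the function $\psi_{t'}$ grows linearly, and $\ip{z(t')}{\psi_{t'}}$ is finite by Theorem~\ref{thm:opt}~(c). Hence $\chi(s)\le\chi(t')<\infty$ for $s\le t'$. By~\eqref{eq:prodD} there is $C$ with $D_s(x,y)\le Cxy$ for $s\in[t,t']$. Theorem~\ref{thm:opt}~(b) and dominated convergence now give
\[
\frac{\psi_t(x)-\psi_{t'}(x)}x\le\ell C\int_t^{t'}\EE_s\big[\min\{X_2,X_3X_4/x\}\big]\,ds\to0\qquad(x\to\infty).
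\]
With~\eqref{eq:slope} this yields $b_4(t)/20\le b_4(t')$, a contradiction. The proof of Theorem~\ref{thm:product} is complete.\qed

\subsection{Many Choices}

We finally prove Theorem~\ref{thm:many}. The lower bound on $1-t^+$ comes from isolated vertices, an obstacle that is also used in~\cite{BFW,Cob,ELMPS}. We have $\dot z_1\ge-2$, so $z_1\ge2/\ell$ up to time $1/2-1/\ell$. After that we use $\dot z_1\ge-\ell z_1$. By~\eqref{eq:isolated},
\[
1-t^+\ge\tfrac2\ell\,e^{-\ell/2-1}.
\]

For the upper bound fix $0<\eps<1/100$. Let $r$ be large in terms of $\eps$, and let $K$ be large in terms of $\eps$ and $r$. Put
\[
u_j=(1-\eps)^j,\qquad t_j=1-u_j,\qquad x_j=\frac{1-\eps}{2u_j}.
\]
So $x_j$ is slightly less than half the mean component size at time $t_j$. Let $J$ be the largest integer with $u_J\ge e^{-(1-7\eps)r}$. Then $J\le r/\eps$.

In \emph{phase} $j$, which is the interval $[t_j,t_{j+1})$, we call an offer \emph{urgent} if it has an entry of size at most $x_j$. From an urgent offer we choose the pair containing the first smallest entry. From any other offer we choose a pair whose larger entry is as small as possible. Let $z$ be the $K$-trajectory with this control. We show by induction on $j\le J$ that
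\begin{enumerate}
\item[(A)] $z_{\le x_{j-1}}(t_j)\le\eps/\ell$,
\item[(B)] $\chi(t)\le11/(1-t)$ for all $t\le t_j$,
\item[(C)] $z_{\le x_j}(t_j)\le\eps^4$.
\end{enumerate}
This suffices. Indeed, (B) gives $z_\omega(t_J)\to0$ as $K\to\infty$, so $t^+\ge t_J$ by Lemma~\ref{lem:compact}. Hence $1-t^+\le e^{-(1-7\eps)r}/(1-\eps)$, and $\eps$ was arbitrary.

The case $j=0$ is trivial, as $x_0<1$. Assume the three statements for $0,\dots,j$, where $j<J$. We begin with three estimates.

\medskip\noindent\emph{Urgent offers.} Consider an urgent offer in phase $i\le j$, and name the chosen pair so that $U$ is the first smallest entry. Given the position and the value of $U$, the partner $V$ has law $z(t)$ conditioned on a set that contains all sizes above $x_i$. By (C) these sizes have probability at least $1/2$. So conditionally $V$ has mean at most $2\chi$, and $V>x_i$ with probability at least $1/2$. The second fact shows that $z_{\le x_i}$ decreases at rate at least $\frac12\EE_t[U;\text{urgent}]$. By (C), the integral of $\EE_t[U;\text{urgent}]$ over phase $i$ is therefore at most $2\eps^4$. So if $t\le t_{j+1}$ and the bound in (B) holds on $[0,t]$, then
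\begin{equation}\label{eq:urgent}
\int_0^t\EE_s[UV;\text{urgent}]\,ds\le\sum_{i\le j}\frac{44\eps^4}{u_{i+1}}\le\frac{44\eps^3}{u_{j+1}}.
\end{equation}

\medskip\noindent\emph{Other offers.} For these, $\max\{U,V\}$ equals $R=\min_i\max\{X_{2i-1},X_{2i}\}$. Let $\kappa=(1-\eps^8)^{r-3}$, which tends to $0$ as $r\to\infty$. If $z_{\le a}(t)\ge\eps^4$, then $\Pr[R>v]\le\kappa(2\chi/v)^3$ for $v\ge a$, by applying Markov's inequality to three of the pairs. Integrating, we see that
\begin{equation}\label{eq:other}
z_{\le a}(t)\ge\eps^4\quad\text{implies}\quad\EE_t[R^2;R>a]\le24\kappa\chi(t)^3/a.
\end{equation}

\medskip\noindent\emph{Components left behind.} For $t$ in phase $i$ let $f_t(x)=e^{-(1-\eps)\ell x(1-t)}\one_{x\le x_{i-1}}$. This is nonincreasing in $x$, so $Df_t\le0$. Let $i<j$ and $x\le x_{i-1}$. By (A), with probability at least $(1-\eps)\ell z_x$ one entry equals $x$ and all others exceed $x_{i-1}$. In that case $Df_t(U,V)=-xf_t(x)$. Since $\dot f_t(x)=(1-\eps)\ell xf_t(x)$, the function $\ip{z(t)}{f_t}$ does not increase within the phase. At time $t_{i+1}$ the cutoff moves from $x_{i-1}$ to $x_i$. As $x_{i-1}u_{i+1}=(1-\eps)^3/2$, statement (A) bounds the resulting jump by $\frac\eps\ell e^{-(1-4\eps)r}$. The initial value is $0$ and there are at most $r/\eps$ jumps, so $\ip{z(t_j)}{f_{t_j}}\le e^{-(1-4\eps)r}$.

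For $x\le\eps/u_j$ we have $f_{t_j}(x)\ge e^{-2\eps r}$. So at time $t_j$ these sizes have total mass at most $e^{-(1-6\eps)r}\le e^{-\eps r}u_j$. Using (C) for the remaining sizes up to $x_j$, we obtain
\begin{equation}\label{eq:behind}
\sum_{x\le x_j}\frac{z_x(t)}x\le e^{-\eps r}u_j+\eps^3u_j\le2\eps^3u_j
\end{equation}
for $t=t_j$. The left hand side is nonincreasing, so this also holds for all later $t$.

\medskip\noindent\emph{Proof of (A) for $j+1$.} In phase $j$, the left hand side of~\eqref{eq:behind} decreases at a rate that is at least the probability of an urgent offer. If (A) failed for $j+1$, this probability would be at least $1-e^{-\eps}\ge\eps/2$ throughout the phase, which has length $\eps u_j$. The total decrease would be at least $\eps^2u_j/2$, which is more than~\eqref{eq:behind} allows.

\medskip\noindent\emph{Proof of (B) for $j+1$.} For $f(x)=1/x$ we have $-1\le Df\le0$, and $Df(x,y)=-1$ if $x+y\le K+1$. Hence
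\begin{equation}\label{eq:number}
1-t\le\sum_xz_x(t)/x\le1-t+2\ell\chi(t)/K.
\end{equation}
Let $t$ be in phase $j$ and put $u=1-t$. The sizes up to $x_j$ contribute at most $u/4$ to this sum by~\eqref{eq:behind}, and the sizes above $2/u$ contribute at most $u/2$. So $z_{\le2/u}(t)\ge x_ju/4\ge1/10$. The same argument applies in the earlier phases. As long as $\chi\le11/u$, we get from~\eqref{eq:other} with $a=2/u$ that $\EE_t[R^2]\le5/u^2$. Since $\dot\chi\le2\EE_t[UV]$, it follows with~\eqref{eq:urgent} that
\[
\chi(t)\le\frac{10}u+\frac{88\eps^3}{u_{j+1}}<\frac{11}u.
\]
By continuity, the bound in (B) persists up to time $t_{j+1}$.

\medskip\noindent\emph{Proof of (C) for $j+1$.} Put $a=x_{j+1}$, so that $2au_{j+1}=1-\eps$. If (C) fails, then $a\ge1$ and $z_{\le a}(t)>\eps^4$ for all $t\le t_{j+1}$. Let $f(x)=(1-2a/x)_+$. Then $f(1)=0$. Moreover, $Df(x,y)$ vanishes if $x,y\le a$, and otherwise it is at most $\min\{x,y\}\le xy/a$. By~\eqref{eq:urgent}, \eqref{eq:other} and (B),
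\[
\ip{z(t_{j+1})}f\le\frac{44\eps^3}{au_{j+1}}+\frac{12\cdot11^3\kappa}{(au_{j+1})^2}\le\frac\eps2.
\]
On the other hand $f(x)\ge1-2a/x$. So by~\eqref{eq:number} and (B),
\[
\ip{z(t_{j+1})}f\ge1-2au_{j+1}-\frac{44a\ell}{u_{j+1}K}>\frac\eps2
\]
for large $K$. This contradiction completes the induction and the proof of Theorem~\ref{thm:many}.\qed

\end{document}
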